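# Cliques minimize the number of copies of every tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-vertex graph of average degree $d\ge t-1$ contains at least $nd(d-1)\cdots(d-t+1)$ labelled copies of every tree with $t$ edges. This counting form of the Erdős–Sós theorem was conjectured by Mubayi and Verstraëte and by Wilson. It was known for $d\ge Ct^4$, and the full range was open even for paths. We characterize equality and find the exact bound for non-integer $d$. The same proof settles the Mubayi–Verstraëte counting conjecture for tight trees in hypergraphs. It also gives sharp counts of antidirected trees in digraphs and of all oriented trees in Eulerian digraphs.

## 1. Introduction

Let $\operatorname{inj}(T,G)$ be the number of labelled copies of $T$ in $G$, that is, of injective homomorphisms $T\to G$. Write $(d)_t=d(d-1)\cdots(d-t+1)$. If $T$ is a tree with $t$ edges and $G$ is an $n$-vertex disjoint union of copies of $K_{d+1}$, then $\operatorname{inj}(T,G)=n(d)_t$. The question is whether a graph with the same order and average degree can contain fewer copies.

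### Previous results

Mubayi and Verstraëte [4] proved that every $n$-vertex graph of average degree $d$ satisfies
$$\operatorname{inj}(T,G)\ge\bigl(1-O(t^5/d^2)\bigr)\,n(d)_t .$$
They conjectured that the error term can be removed for large $d$. Wilson [9] proved this for $d\ge d_0(t)$, where $d_0(t)=O(t^4)$, and characterized equality in that range. The conjecture that $\operatorname{inj}(T,G)\ge n(d)_t$ for all $d\ge t-1$ is posed in [9, Conjecture 1] and in [5]. It implies the Erdős–Sós conjecture, which says that $\operatorname{inj}(T,G)>0$ when $d>t-1$.

The Erdős–Sós conjecture was proved in 2026 by GPT-6 Astra [1, Appendix B.4]; see [2, 7] for simplified proofs. The method was then extended to:

- Kalai's conjecture on tight trees in hypergraphs [5];
- antidirected trees in digraphs [7, 8];
- oriented trees in Eulerian digraphs [6].

These are existence theorems. Mubayi and Verstraëte [5] record that the counting conjecture remains open, even for paths, and they extend it to hypergraphs [5, Conjecture 2]. They also report unverified machine-generated proofs for $d=\Omega(t^3)$, for paths with $d=\Omega(t^2)$, and for $r$-uniform hypergraphs with $d>16r^2t^3$.

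### New results

We prove both counting conjectures in full. For $d=q+\theta\ge t-1$, with $q$ an integer and $0\le\theta<1$, put
$$[d]_t=(1-\theta)(q)_t+\theta\,(q+1)_t .$$
The polynomial $(x)_t$ is convex on $[t-1,\infty)$, and strictly convex there if $t\ge2$. Hence $[d]_t\ge(d)_t$, with strict inequality if $t\ge 2$ and $d$ is not an integer.

**Theorem 1.** *Let $T$ be a tree with $t\ge1$ edges, and let $G$ be an $n$-vertex graph of average degree $d\ge t-1$. Then*
$$\operatorname{inj}(T,G)\ \ge\ n[d]_t\ \ge\ n(d)_t .$$
*For $t\ge2$, we have $\operatorname{inj}(T,G)=n(d)_t$ if and only if $G$ is a disjoint union of copies of $K_{d+1}$, or $T$ is a star and $G$ is $d$-regular.*

Disjoint unions of copies of $K_{q+1}$ and $K_{q+2}$ attain $n[d]_t$. For $d\le t-1$, unions of cliques of order at most $t$ contain no copy of $T$. So Theorem 1 determines the minimum of $\operatorname{inj}(T,G)/|V(G)|$ for every tree and every rational average degree.

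An $r$-uniform hypergraph ($r$-graph) is a *tight $r$-tree* if it can be built from one edge by repeatedly adding an edge made of one new vertex and $r-1$ vertices of an existing edge. With $t$ edges it has $t+r-1$ vertices. We call it a *star* if all its edges contain a common $(r-1)$-set. The *shadow* $\partial H$ of an $r$-graph $H$ is the family of $(r-1)$-sets contained in an edge of $H$.

**Theorem 2.** *Let $r\ge2$, let $T$ be a tight $r$-tree with $t$ edges, and let $H$ be an $r$-graph. Let $\mathcal Y\supseteq\partial H$ be a nonempty family of $(r-1)$-subsets of $V(H)$, and suppose that $d=r|E(H)|/|\mathcal Y|\ge t-1$. Then*
$$\operatorname{inj}(T,H)\ \ge\ (r-1)!\,|\mathcal Y|\,[d]_t\ \ge\ (r-1)!\,|\mathcal Y|\,(d)_t .$$
*For $t\ge2$, the two ends are equal if and only if both of the following hold:*

1. *Every member of $\mathcal Y$ lies in exactly $d$ edges.*
2. *$T$ is a star, or $E(H)$ is a union of complete $r$-graphs on $d+r-1$ vertices, any two of which share at most $r-2$ vertices.*

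Taking $\mathcal Y$ to be all $(r-1)$-sets proves [5, Conjecture 2], and for $r=2$ it gives Theorem 1. For this choice of $\mathcal Y$ and each positive integer $d\ge t-1$, equality occurs for infinitely many $n$, by the existence of designs [3]. The equality cases at the endpoint $d=t-1$ were found earlier by Riordan and Scott [7] for graphs and by Frederickson [2] for hypergraphs.

Our digraphs have no loops or repeated arcs, but opposite arcs are allowed. A digraph is *Eulerian* if every vertex has equal in-degree and out-degree.

**Theorem 3.** *Let $d\ge t-1\ge 0$. Each of the following numbers is at least $n[d]_t$.*

1. *The number of labelled copies of a given oriented tree with $t$ arcs in an Eulerian digraph with $n$ vertices and $dn$ arcs.*
2. *The number of labelled copies of a given antidirected tree (every vertex a source or a sink) with $t$ arcs in any digraph with $n$ vertices and $dn$ arcs.*
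3. *The number of labelled copies of a tree with edges $e_1,\dots,e_t$ in which each $e_i$ is mapped to an edge of $G_i$. Here $G_1,\dots,G_t$ are graphs of average degree $d$ on the same $n$ vertices, and each vertex has the same degree in all of them.*

Unions of cliques show that all three bounds are sharp.

### Method

From the proof of the Erdős–Sós theorem [1] we take two ideas: working with initial segments of a random vertex ordering, and an injection that moves a block of the ordering. We root trees at an edge, as in [5]. The pairing that ends the proof of Lemma 8 is close to the swap used by Riordan and Scott [7] for Eulerian digraphs.

The existence proofs bound how often an initial segment contains no rooted copy of the tree. We instead control the whole lower tail of the number of rooted copies, and compare it with the lower tail in a clique (Proposition 6). Two new inequalities preserve this comparison without loss. A potential function handles the addition of a root edge (Section 4). An area argument reduces the product that arises from gluing two trees to a sum of two tail bounds (Section 5). The proof is self-contained and does not assume the Erdős–Sós theorem.

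We write $u_+=\max(u,0)$, and $S+v$ and $S-v$ for adding and removing an element. As usual, $\binom js=0$ for integers $0\le j<s$.

## 2. A common generalization

Fix a tight $r$-tree $T$ with $t$ edges and a set $V$ of size $n$. A *face* is an $(r-1)$-subset of an edge of $T$. For graphs, a face is a single vertex.

Suppose that each edge $e$ of $T$ is given a set $\mathcal E_e$ of injections $e\to V$. An *embedding* of a tight tree $T'\subseteq T$ is an injection $V(T')\to V$ whose restriction to each edge $e$ of $T'$ lies in $\mathcal E_e$.

Let $R\subset e$ be a face and let $y:R\to V$ be an injection. Put $U_y=V\setminus y(R)$. For $w\in U_y$, let $y+_ew$ be the extension of $y$ to $e$ that sends the remaining vertex to $w$. Define
$$L_e(y)=\{w\in U_y:\ y+_ew\in\mathcal E_e\}.$$

The system $(\mathcal E_e)$ is *balanced* if $|L_e(y)|=|L_f(y)|$ for every face $R$, all edges $e,f\supset R$, and every injection $y:R\to V$. In a balanced system, call $y$ *active* if this common size is positive. Summing over $y$ shows that $|\mathcal E_e|=|\mathcal E_f|$ when $e$ and $f$ share a face. Hence all the sets $\mathcal E_e$ have the same size $M$.

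**Theorem 4.** *Let $(\mathcal E_e)$ be balanced, and let $N>0$ be such that each face has at most $N$ active injections. Then, for every integer $q\ge t-1$, the number $\operatorname{emb}(T)$ of embeddings of $T$ satisfies*
$$\operatorname{emb}(T)\ \ge\ (q)_{t-1}\bigl(tM-(t-1)(q+1)N\bigr). \tag{1}$$

If $d=M/N\ge t-1$ and $q=\lfloor d\rfloor$, then the right side of (1) equals $N[d]_t$.

To obtain the inequality in Theorem 2, let $\mathcal E_e$ consist of all bijections from $e$ to edges of $H$. Then $M=r!|E(H)|$, and we take $N=(r-1)!|\mathcal Y|$.

To obtain Theorem 3, take $r=2$ and $N=n$. In parts 1 and 2, let $\mathcal E_e$ consist of the maps that send the arc $e$ to an arc of the digraph, preserving direction. Each $L_e(y)$ is then an in-neighbourhood or an out-neighbourhood, and either hypothesis makes the system balanced. In part 3, let $\mathcal E_{e_i}$ consist of the bijections from $e_i$ to edges of $G_i$.

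It remains to prove Theorem 4 and the equality statement in Theorem 2. Inequality (1) is trivial if $M=0$, so we assume $M>0$. Put $d=M/N$ and $m=n-r+1\ge1$.

## 3. The induction hypothesis

### States

Given an ordering of a set, let $P_w$ be the set of elements strictly before $w$. In a uniformly random ordering of an $m$-set, the probability that $P_w$ is a specified $p$-set not containing $w$ is
$$\rho_p=\frac{p!\,(m-1-p)!}{m!}.$$

For an edge $e$ of $T$, define a finite measure space by
$$\Omega_e=\{(x,P):x\in\mathcal E_e,\ P\subseteq V\setminus x(e)\},\qquad \mu(x,P)=\rho_{|P|}/N .$$
For every face $R\subset e$ and every function $\Phi$ on $\Omega_e$, we have
$$\int_{\Omega_e}\Phi\,d\mu=\frac1N\sum_y\ \mathbb E\sum_{w\in L_e(y)}\Phi(y+_ew,\,P_w). \tag{2}$$
Here $y$ runs over the active injections of $R$, and the expectation is over a uniformly random ordering of $U_y$. The left side does not depend on $R$, which lets us change faces during the induction. Taking $\Phi=1$ gives $\mu(\Omega_e)=d$.

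Let $h_{T,e}(x,P)$ be the number of embeddings of $T$ that extend $x$ and map $V(T)\setminus e$ into $P$, divided by $(t-1)!$. In a random ordering, a given element comes after $t-1$ other given elements with probability $1/t$. So (2) gives
$$\int h_{T,e}\,d\mu=\frac{\operatorname{emb}(T)}{N\,t!}. \tag{3}$$

### Large functions

When the host is the graph $K_{d+1}$ and $N=d+1$, the function $h_{T,e}$ equals $\binom j{t-1}$ on the states with $|P|=j$. These states have total mass one for each $j=0,\dots,d-1$. For all integers $q,s\ge0$ we have
$$\sum_{j\ge0}\left(\binom qs-\binom js\right)_+=q\binom qs-\binom q{s+1}=s\binom{q+1}{s+1}. \tag{4}$$
This suggests the following definition.

**Definition.** Let $s\ge0$ be an integer. A nonnegative function $h$ on a finite measure space is *$s$-large* if
$$\int\left(\binom qs-h\right)_+d\mu\ \le\ s\binom{q+1}{s+1}\qquad\text{for all integers }q\ge0. \tag{5}$$

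For $s\ge1$ and $\alpha>0$, put
$$\kappa_s(\alpha)=\#\Bigl\{j\ge0:\binom js<\alpha\Bigr\}.$$
For $i\ge s$, the function $\kappa_s$ equals $i$ exactly on the interval $\bigl(\binom{i-1}s,\binom is\bigr]$, which has length $\binom{i-1}{s-1}$.

**Lemma 5.** *If $s\ge1$ and $h$ is $s$-large, then for every real $\lambda\ge0$,*
$$\int_0^\lambda\mu(h<\alpha)\,d\alpha\ \le\ \int_0^\lambda\kappa_s(\alpha)\,d\alpha .$$

*Proof.* The left side equals $\int(\lambda-h)_+\,d\mu$, which is convex in $\lambda$. The right side equals $\sum_{j\ge0}\bigl(\lambda-\binom js\bigr)_+$, which is affine between consecutive numbers of the form $\binom qs$. These numbers include $0$ and are unbounded. The inequality holds at each of them by (4) and (5), so it holds for all $\lambda\ge0$. ∎

**Proposition 6.** *Under the hypotheses of Theorem 4, $h_{T,e}$ is $(t-1)$-large for every edge $e$ of $T$.*

*Proof of Theorem 4 from Proposition 6.* Apply $h\ge\lambda-(\lambda-h)_+$ with $h=h_{T,e}$ and $\lambda=\binom q{t-1}$. By (3) and (5),
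$$\frac{\operatorname{emb}(T)}{N\,t!}\ \ge\ d\binom q{t-1}-\int\left(\binom q{t-1}-h_{T,e}\right)_+d\mu\ \ge\ d\binom q{t-1}-(t-1)\binom{q+1}t. \tag{6}$$
Multiplying by $N\,t!$ gives (1). ∎

### Splitting the tree

**Lemma 7.** *Let $t\ge2$ and $e\in E(T)$. Then $E(T)$ can be partitioned into two tight trees $T_1,T_2$ with $e\in E(T_2)$, so that $R=V(T_1)\cap V(T_2)$ is a face contained in $e$ and in some edge $f$ of $T_1$.*

*Proof.* Let $g$ be the last edge added in a construction of $T$, and let $g'$ be the edge to which it was attached. If $e=g$, take $T_1=T-g$ and $T_2=\{g\}$. If $t=2$ and $e=g'$, take $T_1=\{g\}$ and $T_2=\{g'\}$. Otherwise, split $T-g$ at $e$ by induction, and add $g$ to the part containing $g'$. ∎

In Sections 4 and 5 we fix any splitting as in Lemma 7, and write
$$a=|V(T_1)\setminus R|=|E(T_1)|\ge1,\qquad b=|V(T_2)\setminus e|=|E(T_2)|-1\ge0.$$
Thus $a+b=t-1$. The restrictions of the system to $T_1$ and $T_2$ satisfy the hypotheses of Theorem 4 with the same $N$. Put $h_1=h_{T_1,f}$ and $h_2=h_{T_2,e}$.

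For an active $y:R\to V$ and $S\subseteq U_y$, let $F_y(S)$ be the number of embeddings of $T_1$ that extend $y$ and map $V(T_1)\setminus R$ into $S$, divided by $a!$. The function $F_y$ is nondecreasing, and $F_y(\varnothing)=0$. Define $F$ on $\Omega_e$ by
$$F(x,P)=F_{x|_R}(P).$$
If $b=0$, then $F=h_{T,e}$.

## 4. Adding a root edge

**Lemma 8.** *Let $U$ be an $m$-set, and let $A,B\subseteq U$ satisfy $|A|=|B|$. Let $\Gamma:2^U\to[0,\infty)$, and let $g_v:2^{U-v}\to[0,\infty)$ for $v\in A$. Suppose that*
$$\sum_{w\in S}\bigl(\Gamma(S)-\Gamma(S-w)\bigr)=\sum_{v\in A\cap S}g_v(S-v)\qquad\text{for all }S\subseteq U. \tag{7}$$
*Then, for all integers $a\ge1$ and $q\ge0$, a uniformly random ordering of $U$ satisfies*
$$\mathbb E\sum_{w\in B}\left(\binom qa-\Gamma(P_w)\right)_+\ \le\ \sum_{j=0}^{q-1}\mathbb E\sum_{v\in A}\left(\binom j{a-1}-g_v(P_v)\right)_+\ +\ \binom{q+1}{a+1}. \tag{8}$$

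*Proof.* Write $C_j=\binom ja$. Then $C_0=0$ and $C_{j+1}-C_j=\binom j{a-1}$. Define
$$\psi(u)=\sum_{j=0}^{q-1}\left(\binom j{a-1}-u\right)_+,\qquad \Theta(u)=\sum_{j=1}^q(C_j-u)_+ .$$

For $S\subseteq U$, let $k=k(S)$ be the number of $j\in\{1,\dots,q\}$ with $C_j<\Gamma(S)$. These indices are $1,\dots,k$. Define the nonnegative quantities
$$\gamma(S)=C_q-C_k,\qquad \ell(S,w)=\bigl(C_k-\Gamma(S-w)\bigr)_+\quad(w\in S).$$

For $w\in S$ and $u\ge0$ we have
$$\bigl(C_q-\Gamma(S-w)\bigr)_+\ \le\ \gamma(S)+\ell(S,w), \tag{9}$$
$$\gamma(S)\ \le\ \psi(u)+(q-k)u, \tag{10}$$
$$(q-k)\bigl(\Gamma(S)-\Gamma(S-w)\bigr)+\ell(S,w)\ \le\ \Theta(\Gamma(S-w))-\Theta(\Gamma(S)). \tag{11}$$

Inequality (9) is immediate. For (10), sum $\binom j{a-1}\le\bigl(\binom j{a-1}-u\bigr)_++u$ over $k\le j\le q-1$.

For (11), consider the right side term by term. Each index $j>k$ has $C_j\ge\Gamma(S)$, so it contributes at least $\Gamma(S)-\Gamma(S-w)$. Each index $j\le k$ contributes $(C_j-\Gamma(S-w))_+\ge0$, and for $j=k$ this is $\ell(S,w)$. If $k=0$, then $\ell(S,w)=0$. This proves (11).

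Now sum (10) over $v\in A\cap S$ with $u=g_v(S-v)$. Using (7) and then (11), we get
$$\sum_{v\in A\cap S}\gamma(S)+\sum_{w\in S}\ell(S,w)\ \le\ \sum_{v\in A\cap S}\psi\bigl(g_v(S-v)\bigr)+\sum_{w\in S}\bigl[\Theta(\Gamma(S-w))-\Theta(\Gamma(S))\bigr].$$

Multiply by $\rho_{|S|-1}$ and sum over nonempty $S$. The first sum on the right becomes $\mathbb E\sum_{v\in A}\psi(g_v(P_v))$. The second telescopes along each ordering, and becomes
$$\mathbb E\sum_{w\in U}\bigl[\Theta(\Gamma(P_w))-\Theta(\Gamma(P_w+w))\bigr]=\Theta(\Gamma(\varnothing))-\Theta(\Gamma(U))\le\Theta(0)=\binom{q+1}{a+1}.$$
Therefore the right side of (8) is at least
$$\sum_{S\ne\varnothing}\rho_{|S|-1}\left(\sum_{v\in A\cap S}\gamma(S)+\sum_{w\in S}\ell(S,w)\right). \tag{12}$$

The left side of (8) equals
$$\sum_{S\ne\varnothing}\rho_{|S|-1}\sum_{w\in B\cap S}\bigl(C_q-\Gamma(S-w)\bigr)_+ . \tag{13}$$
If $A=B$, then (9) shows at once that (13) is at most (12). This is the only case needed for Theorems 1 and 2.

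In general, choose a bijection $\sigma:B\to A$ that fixes $A\cap B$ pointwise. Regard (12) as a sum of $\gamma$-terms indexed by pairs $(S,v)$ and $\ell$-terms indexed by pairs $(S,w)$. Consider a term $(S,w)$ of (13), and put $v=\sigma(w)$.

- If $v\in S$, then (9) bounds it by the $\gamma$-term $(S,v)$ plus the $\ell$-term $(S,w)$.
- If $v\notin S$, then $v\in A\setminus B$. Put $S'=S-w+v$. Since $|S'|=|S|$ and $S'-v=S-w$, inequality (9) bounds it by the $\gamma$-term $(S',v)$ plus the $\ell$-term $(S',v)$.

No term of (12) is used twice. Indeed, a $\gamma$-term $(S,v)$ determines $w=\sigma^{-1}(v)$. It can be used only by $(S,w)$ if $w\in S$, and only by $(S-v+w,w)$ if $w\notin S$. An $\ell$-term $(S,z)$ can be used only in the first case if $z\in B$, and only in the second if $z\notin B$. In either case it determines the term that uses it.

All terms of (12) are nonnegative, so (13) is at most (12). ∎

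**Lemma 9.** *If $h_1$ is $(a-1)$-large on $\Omega_f$, then $F$ is $a$-large on $\Omega_e$.*

*Proof.* For each active $y:R\to V$, apply Lemma 8 with
$$U=U_y,\quad A=L_f(y),\quad B=L_e(y),\quad \Gamma=F_y,\quad g_v(P)=h_1(y+_fv,P).$$
Balance gives $|A|=|B|$.

We check (7). Every embedding counted by $F_y(S)$ uses exactly $a$ elements of $S$, so the left side is $aF_y(S)$. Classifying these embeddings by the image of the vertex of $f\setminus R$ gives
$$a!\,F_y(S)=(a-1)!\sum_{v\in A\cap S}g_v(S-v).$$
So the right side of (7) is also $aF_y(S)$.

Sum (8) over the at most $N$ active injections $y$ and divide by $N$. Using (2) for both $e$ and $f$, we obtain
$$\begin{aligned}
\int_{\Omega_e}\left(\binom qa-F\right)_+d\mu
&\le\sum_{j=0}^{q-1}\int_{\Omega_f}\left(\binom j{a-1}-h_1\right)_+d\mu+\binom{q+1}{a+1}\\
&\le(a-1)\sum_{j=0}^{q-1}\binom{j+1}a+\binom{q+1}{a+1}\\
&=a\binom{q+1}{a+1}.
\end{aligned}$$
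This is (5) with $s=a$. ∎

## 5. Gluing

In this section $b\ge1$, and we put $s=a+b=t-1$.

An *ordered state* is a triple $\omega=(y,\pi,w)$, where $y:R\to V$ is active, $\pi$ is an ordering of $U_y$, and $w\in L_e(y)$. Give each ordered state mass $1/(N\,m!)$. By (2), the map $\omega\mapsto(y+_ew,P_w)$ carries this measure to the measure $\mu$ on $\Omega_e$. We therefore call both measures $\mu$, and regard $F$, $h_2$ and $h_{T,e}$ as functions of $\omega$.

Thus $F(\omega)$ is the value of $F_y$ on the elements before $w$. Let $F^{\rightarrow}(\omega)$ be its value on the elements after $w$. For an integer $q\ge0$, define
$$Q_q=\{(\alpha,\beta)\in(0,\infty)^2:\ \kappa_a(\alpha)+\kappa_b(\beta)\le q\},$$
$$\varepsilon_q=\iint_{Q_q}\mu\bigl(F^{\rightarrow}<\alpha\text{ and }h_2<\beta\bigr)\,d\alpha\,d\beta\ \ge\ 0.$$
The term $\varepsilon_q$ is needed only for the equality cases.

**Lemma 10.** *If $F$ is $a$-large and $h_2$ is $b$-large, then for every integer $q\ge0$,*
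$$\int\left(\binom qs-h_{T,e}\right)_+d\mu\ \le\ s\binom{q+1}{s+1}-\varepsilon_q .$$
*In particular, $h_{T,e}$ is $s$-large.*

*Proof.* **Step 1: separate the two trees in the ordering.** For $\omega=(y,\pi,w)$, consider those embeddings counted by $h_{T,e}(\omega)$ in which all images of $V(T_1)\setminus R$ precede all images of $V(T_2)\setminus e$ in $\pi$. Let $h^*(\omega)$ be their number divided by $a!\,b!$.

If $P_w$ is reordered uniformly at random, then each embedding has this property with probability $a!\,b!/s!$. So the average of $h^*$ over these reorderings is $h_{T,e}$. By Jensen's inequality,
$$\int\left(\binom qs-h_{T,e}\right)_+d\mu\ \le\ \int\left(\binom qs-h^*\right)_+d\mu. \tag{14}$$

**Step 2: express the count as an area.** Let $S_i$ be the set of the first $i$ elements of $\pi$, and put $x=y+_ew$. Classify the embeddings counted by $h^*(\omega)$ by the position $i$ of the last image of $V(T_1)\setminus R$. Given $i$, the two parts can be chosen independently, because one lies in $S_i$ and the other in $P_w\setminus S_i$. Hence
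$$h^*(\omega)=\sum_{i=1}^{|P_w|}\bigl(F_y(S_i)-F_y(S_{i-1})\bigr)\,h_2(x,P_w\setminus S_i).$$
This is the area of the disjoint union of rectangles
$$W(\omega)=\bigcup_{i=1}^{|P_w|}\ \bigl(F_y(S_{i-1}),F_y(S_i)\bigr]\times\bigl(0,\,h_2(x,P_w\setminus S_i)\bigr].$$

**Step 3: bound how often a point is missed.** We claim that for all $\alpha,\beta>0$,
$$\mu\{\omega:(\alpha,\beta)\notin W(\omega)\}\ \le\ \mu(F<\alpha)+\mu\bigl(F^{\rightarrow}\ge\alpha\text{ and }h_2<\beta\bigr). \tag{15}$$

Suppose that $(\alpha,\beta)\notin W(\omega)$ and $F(\omega)\ge\alpha$. Write $\pi$ as a concatenation $I\,J\,w\,Z$, where $I$ is the shortest initial segment with $F_y(I)\ge\alpha$. The words $J$ and $Z$ may be empty. Since $(\alpha,\beta)\notin W(\omega)$, we have $h_2(x,J)<\beta$. Map
$$(y,\ I\,J\,w\,Z,\ w)\ \longmapsto\ (y,\ J\,w\,I\,Z,\ w).$$
The image satisfies $h_2<\beta$. It also satisfies $F^{\rightarrow}\ge\alpha$, because $F_y$ is nondecreasing.

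This map is injective. In the image, $J$ is the word before $w$, and $I$ is the shortest initial segment of the word after $w$ on which $F_y\ge\alpha$. All ordered states have the same mass, so (15) follows.

**Step 4: integrate over $Q_q$.** For $k\ge s$, the set on which $\kappa_a(\alpha)+\kappa_b(\beta)=k$ has area
$$\sum_{\substack{i+j=k\\ i\ge a,\ j\ge b}}\binom{i-1}{a-1}\binom{j-1}{b-1}=\binom{k-1}{s-1}.$$
Both sides count the compositions of $k$ into $a+b$ positive parts. Consequently,
$$\operatorname{area}(Q_q)=\binom qs,\qquad \iint_{Q_q}\bigl(\kappa_a(\alpha)+\kappa_b(\beta)\bigr)\,d\alpha\,d\beta=\sum_{k=s}^qk\binom{k-1}{s-1}=s\binom{q+1}{s+1}. \tag{16}$$

By Step 2 and (16), we have $\bigl(\binom qs-h^*(\omega)\bigr)_+\le\operatorname{area}(Q_q\setminus W(\omega))$. Integrating over $\omega$ and using (15) gives
$$\int\left(\binom qs-h^*\right)_+d\mu\ \le\ \iint_{Q_q}\bigl(\mu(F<\alpha)+\mu(h_2<\beta)\bigr)\,d\alpha\,d\beta-\varepsilon_q .$$

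Every nonempty horizontal or vertical section of $Q_q$ is an interval $(0,\lambda]$. Apply Lemma 5 to $F$ on each horizontal section and to $h_2$ on each vertical section. This bounds the last double integral by
$$\iint_{Q_q}\bigl(\kappa_a(\alpha)+\kappa_b(\beta)\bigr)\,d\alpha\,d\beta .$$
The lemma now follows from (14) and (16). ∎

*Proof of Proposition 6.* We use induction on $t$. If $t=1$, then $h_{T,e}$ is identically $1$, and so it is $0$-large.

If $t\ge2$, split $T$ by Lemma 7. Both $T_1$ and $T_2$ have fewer edges than $T$, so $h_1$ is $(a-1)$-large and $h_2$ is $b$-large. By Lemma 9, $F$ is $a$-large. If $b=0$, then $h_{T,e}=F$ and $a=t-1$, so we are done. If $b\ge1$, apply Lemma 10. ∎

This proves Theorem 4. Theorem 3 and the inequalities in Theorems 1 and 2 follow.

## 6. The cases of equality

We now prove the equality statement of Theorem 2, which contains that of Theorem 1. Let $t\ge2$. For an $(r-1)$-set $Y$, put $L(Y)=\{v:Y+v\in E(H)\}$. Note that
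$$(r-1)!\,|\mathcal Y|\,(d)_t=r!\,|E(H)|\,(d-1)_{t-1}. \tag{17}$$
If $T$ is a star, then
$$\operatorname{inj}(T,H)=(r-1)!\sum_{Y\in\mathcal Y}\bigl(|L(Y)|\bigr)_t. \tag{18}$$

**Sufficiency.** For stars, use (18). Otherwise, $H$ is a union of cliques as in condition 2. A copy of $T$ stays inside the clique containing its first edge. There are $r!|E(H)|$ ways to map that edge and $(d-1)_{t-1}$ ways to map the other vertices. This gives (17).

**Necessity.** Suppose that equality holds. Then $[d]_t=(d)_t$, so $d$ is an integer.

We also have $\mathcal Y=\partial H$. Otherwise, replacing $\mathcal Y$ by $\partial H$ would increase $d$. By (17), Theorem 2 would then give a strictly larger lower bound.

Suppose first that $T$ is a star. The sequence $(k)_t$, for $k=0,1,2,\dots$, is convex. Its second difference at $k=d$ is $t(t-1)(d-1)_{t-2}>0$. It therefore has a supporting line that touches it only at $d$. The numbers $|L(Y)|$ have mean $d$, so (18) forces all of them to equal $d$.

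Now suppose that $T$ is not a star, so $t\ge3$. Let $f$ be the last edge in a construction of $T$, attached along the face $R$ to the edge $e$. Use the splitting $T_1=\{f\}$, $T_2=T-f$. Then
$$a=1,\qquad 1\le b=t-2\le d-1,\qquad F_y(S)=|S\cap L(y(R))|.$$

Equality holds throughout (6) with $q=d$, so Lemma 10 gives $\varepsilon_d=0$. The region $Q_d$ contains the rectangle $(0,1]\times\bigl(0,\binom{d-1}b\bigr]$, and every ordered state has positive mass. Hence every ordered state $\omega$ satisfies
$$F^{\rightarrow}(\omega)=0\quad\Longrightarrow\quad h_2(\omega)\ge\binom{d-1}b. \tag{19}$$

Take any $Y\in\partial H$, any bijection $y:R\to Y$, and any $w\in L(Y)$. Choose an ordering of $U_y$ with $P_w=L(Y)-w$. No element of $L(Y)$ comes after $w$, so (19) gives
$$\binom{d-1}b\ \le\ h_2\bigl(y+_ew,\,L(Y)-w\bigr)\ \le\ \binom{|L(Y)|-1}b. \tag{20}$$
The upper bound comes from counting all injections of $V(T_2)\setminus e$ into $L(Y)-w$.

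Since $1\le b\le d-1$, inequality (20) gives $|L(Y)|\ge d$. The mean of $|L(Y)|$ over $\partial H$ is $d$, so $|L(Y)|=d$ for every $Y\in\partial H$. This is condition 1.

Both inequalities in (20) are therefore equalities, for every choice of $Y$, $y$ and $w$. So every injection of $V(T_2)$ that maps $R$ onto $Y$ and the other vertices into $L(Y)$ is an embedding of $T_2$.

Because $T$ is not a star, some edge of $T_2$ does not contain $R$. Join $e$ to such an edge by a sequence of edges of $T_2$ in which consecutive edges share a face. The first edge $g$ of the sequence that does not contain $R$ satisfies $|g\cap R|=r-2$. Since $|V(T_2)\setminus R|=t-1\le d$, every injection of the two vertices of $g\setminus R$ into $L(Y)$ extends to an injection of $V(T_2)\setminus R$ into $L(Y)$. It follows that
$$Y-c+u+v\in E(H)\qquad\text{for all }c\in Y\text{ and all distinct }u,v\in L(Y). \tag{21}$$

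Put $\overline Y=Y\cup L(Y)$, a set of size $d+r-1$. For $c\in Y$ and $u\in L(Y)$, the set $Y'=Y-c+u$ lies in $\partial H$. By (21), we have $L(Y')\supseteq L(Y)-u+c$. Comparing sizes gives $\overline{Y'}=\overline Y$.

Repeating such exchanges shows that every $(r-1)$-subset $Y'$ of $\overline Y$ lies in $\partial H$ and satisfies $\overline{Y'}=\overline Y$. Hence each $\overline Y$ spans a complete $r$-graph, and two distinct sets of this form share at most $r-2$ vertices. Every edge of $H$ lies in one of them. This is condition 2, and the proof is complete. ∎

## 7. Three consequences

Let $T$ be a tree with $t$ edges.

**Sharp supersaturation.** Take $q=t-1$ in (1). An $n$-vertex graph with $(t-1)n/2+k$ edges contains at least $2k\cdot t!$ labelled copies of $T$. Disjoint unions of copies of $K_t$ and $K_{t+1}$ attain this.

**A matrix inequality.** Let $(p_{uv})$ be a symmetric $n\times n$ matrix with entries in $[0,1]$, zero diagonal, and average row sum $d\ge t-1$. Then
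$$\sum_{\substack{\varphi:V(T)\to\{1,\dots,n\}\\ \varphi\text{ injective}}}\ \prod_{ij\in E(T)}p_{\varphi(i)\varphi(j)}\ \ge\ n[d]_t .$$
To see this, include each edge $uv$ independently with probability $p_{uv}$. Then take expectations in (1) with $q=\lfloor d\rfloor$, using that its right side is affine in the number of edges.

**Ramsey multiplicity.** If $(n-1)/k\ge t-1$, then every $k$-colouring of the edges of $K_n$ contains at least $kn\,[(n-1)/k]_t$ monochromatic labelled copies of $T$. This is Theorem 1 applied to the disjoint union of the $k$ spanning colour classes. Equality holds whenever every colour class is a spanning disjoint union of cliques of order $(n-1)/k+1$. An example is the colouring of the pairs of points of an affine plane by the direction of the line through them.
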